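\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{appthm}{Theorem A}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\fs{\mathfrak{s}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\bp{\mathbf{p}}
\def\bC{\mathbf{C}}
\def\bH{\mathbf{H}}
\def\vol{\mathrm{vol}}

\title[Almost existence in dimension four]{Almost existence in dimension four fails only on circle bundles over the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in any symplectic four-manifold almost every parallel copy of a closed connected coorientable hypersurface $Y$ carries a closed characteristic, unless $Y$ is a principal circle bundle over $T^2$ and the symplectic class restricts irrationally to $Y$. All of these exceptions occur, by constructions of Zehnder and Usher. As a consequence we disprove Usher's conjecture that every closed symplectic four-manifold with $b^+>1$ admits an aperiodic symplectic form: the product of two surfaces of genus two is a counterexample. We also obtain the almost existence theorem on every four-manifold with a rational symplectic form, including the standard $T^4$, and conclude that aperiodicity is not invariant under deformation. The proof combines Seiberg--Witten Floer theory in a two-parameter family with a spectral flow estimate that is linear in the energy.
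\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a compact regular level set of a smooth function $H$ on a symplectic manifold $(X,\omega)$. The periodic orbits of $H$ on $Y$ are the closed leaves of the line field $\ker(\omega|_Y)$, and are called \emph{closed characteristics}. A single level need not carry any. In $\R^{2n}$, however, Hofer and Zehnder \cite{HZ87} found them on a dense set of levels, and Struwe \cite{St} on almost every level. This ``almost existence'' holds whenever the Hofer--Zehnder capacity is finite \cite{HZ94}. It fails for Zehnder's irrational symplectic forms on the torus \cite{Ze}.

Usher \cite{U} calls a symplectic form on a closed connected manifold \emph{aperiodic} if some nonconstant Hamiltonian has no nonconstant periodic orbit. Equivalently, some closed hypersurface has a tubular neighborhood none of whose slices carries a closed characteristic \cite[Proposition 1.5]{U}. His main theorem \cite[Theorem 1.6]{U} produces such forms on elliptic surfaces, on four-manifolds with arbitrary fundamental group, and throughout a large region of the geography plane. They cannot exist when $b^+=1$ \cite[Theorem 1.2]{U}. He conjectured that they exist on every closed symplectic four-manifold with $b^+>1$ \cite[Conjecture 1.8]{U}, and asked whether aperiodicity is preserved by deformation \cite[Question 1.7]{U}.

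Call a real cohomology class \emph{rational} if it is a real multiple of a class with rational coefficients, and \emph{irrational} otherwise. In particular zero is rational. In all of Usher's four-dimensional examples the hypersurface is a principal circle bundle over $T^2$, on which the symplectic class is irrational. We show that both features are forced, in every ambient manifold, even if closed characteristics are only assumed to be absent from a set of levels of positive measure.

\begin{theorem}\label{main}
Let $Y$ be a closed connected three-manifold and let $\kappa\in H^2(Y;\R)$. The following are equivalent.
\begin{itemize}
\item[(i)] For some interval $I$ there is a symplectic form on $I\times Y$ in the class $\kappa$ such that $\{s\}\times Y$ has no closed characteristic for a set of $s\in I$ of positive measure.
\item[(ii)] There is such a form for which no $\{s\}\times Y$ has a closed characteristic.
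\item[(iii)] $Y$ is diffeomorphic to a principal circle bundle over $T^2$, and $\kappa$ is irrational.
\end{itemize}
\end{theorem}

\begin{cor}\label{conjfalse}
If a closed aspherical four-manifold admits an aperiodic symplectic form, then its fundamental group contains that of a principal circle bundle over $T^2$. In particular, no symplectic form is aperiodic on
\begin{itemize}
\item[(i)] a product $\Sigma_g\times\Sigma_h$ of closed oriented surfaces of genera $g,h\geq2$;
\item[(ii)] a closed complex hyperbolic surface;
\item[(iii)] $S^1\times M$, where $M$ is a closed fibered hyperbolic three-manifold.
\end{itemize}
Since $b^+(\Sigma_g\times\Sigma_h)=2gh+1$, Conjecture 1.8 of \cite{U} is false.
\end{cor}

\begin{cor}\label{rational}
Let $(X,\omega)$ be a symplectic four-manifold without boundary, not necessarily compact, with $[\omega]$ rational. If $H\co X\to\R$ is smooth and proper, then $H^{-1}(c)$ contains a nonconstant periodic orbit for almost every $c\in H(X)$. Hence every symplectic form on a closed four-manifold can be deformed to one that is not aperiodic, and the answer to Question 1.7 of \cite{U} is negative.
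\end{cor}

The implication (i)$\Rightarrow$(iii) in Theorem \ref{main} is the new one, and is proved in Section \ref{vanish}. The implication (ii)$\Rightarrow$(i) is trivial, and (iii)$\Rightarrow$(ii) is the construction of Zehnder and Usher, which we recall in Section \ref{ex}.

The closest earlier result is that of Hutchings and Taubes \cite{HT}: a \emph{stable} hypersurface without closed characteristics is a torus bundle over the circle. Cardona and Rechtman \cite{CR} studied that case further. Near a stable hypersurface all levels of a suitable family have the same characteristic foliation, so Theorem \ref{main} recovers this result of \cite{HT}. Without stability, almost existence has been derived from properties of the ambient manifold, such as finite capacity, a supply of holomorphic curves \cite{FH,Pr}, or the topology of the base of a cotangent bundle \cite{BDHO}. Our argument uses only a collar of $Y$. For a recent application of Usher's examples, see \cite{Be}.

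Two problems are left open. Our constants depend on the hypersurface, so we do not decide whether the standard $T^4$ has finite Hofer--Zehnder capacity. Nor do we decide whether Usher's conjecture holds for simply connected manifolds.

\subsection{Summary of the argument}
The framework is that of Taubes's proof of the Weinstein conjecture \cite{T1,T2}, which he extended to volume-preserving flows in \cite{T3}. Perturb the Seiberg--Witten equations on $Y$ by $r\omega_s$, where $\omega_s$ is the restriction of $\omega$ to $\{s\}\times Y$. There is one trivial solution. Other solutions converge to closed characteristics as $r\to\infty$, provided that their energy $\cE$ stays bounded. For a single hypersurface no such bound need hold.

We therefore vary both $r$ and $s$. We show that the action $\ell$ of a nontrivial solution of fixed degree satisfies
\[
\partial_s\ell\leq-c\,\cE,\qquad |\partial_r\ell|\leq Cr^{-3/2}\cE .
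\]
Because $r^{-3/2}$ is integrable, one can travel from $r=r_0$ to any larger value $r=R$, or back, without raising the action, at the price of a small increase in $s$. If a set of levels of positive measure has no closed characteristics, then crossing these levels at $r=R$ lowers the action by an amount that tends to infinity with $R$. A Floer class carried around the resulting loop returns to itself with lower action, so it must vanish. This use of monotonicity in $s$ is modeled on Struwe's \cite{St}.

Thus almost all of the Floer homology of $Y$, and of its finite covers, is zero. Known nonvanishing theorems then exclude rational classes, and an argument of Friedl and Vidussi \cite{FV} identifies $Y$.

\subsection{Outline of the paper}
Section \ref{mono} relates solutions of the equations to closed characteristics. Section \ref{degree} proves the spectral flow estimate and deduces the two inequalities above. Section \ref{floer} turns such inequalities into estimates for continuation maps, and Section \ref{vanish} carries out the loop argument. Section \ref{ex} contains the examples and the proofs of the corollaries. The Appendix collects the topological results that we quote.

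\section{Monopoles and closed characteristics}\label{mono}

Let $I$ be a compact interval and let $\omega=\omega_s+ds\wedge\lambda_s$ be a symplectic form on $I\times Y$, where $\omega_s$ and $\lambda_s$ are forms on $Y$. Then
\[
d\omega_s=0,\qquad \partial_s\omega_s=d\lambda_s,\qquad \lambda_s\wedge\omega_s>0,
\]
the last condition defining the orientation of $Y$. Put $\kappa=[\omega_s]$. Let $\cA\subset I$ be the set of $s$ for which $\ker\omega_s$ has no closed leaf. It is measurable, because having a closed leaf of length at most a given number is a closed condition.

In this section and the next, $r$ is large, and $c,C$ are positive constants that do not depend on $r$, on $s$, or on the solution considered.

\subsection{The equations}
We use the conventions of \cite{KM}. Fix a metric $g$ and a spin$^c$ structure $\fs$, with spinor bundle $S$ and Clifford multiplication $\rho$. A configuration $x=(A,\Psi)$ consists of a spin$^c$ connection and a spinor. Write $A=A_0-ia$, with $A_0$ fixed and $a$ a real one-form, and put
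\[
F=\tfrac i2F_{A^t}=F_0+da ,
\]
where $A^t$ is the induced connection on $\det S$. Thus $[F]=\pi c_1(\fs)$. When $c_1(\fs)$ is torsion we take $F_0=0$. Define
\[
cs(A)=\frac12\int_Ya\wedge(F+F_0),\qquad \cL(x)=cs(A)+\frac12\int_Y\langle D_A\Psi,\Psi\rangle .
\]
The \emph{action} at the parameter $p=(r,s)$ is
\begin{equation}\label{action}
\ell_p(x)=\frac1r\cL(x)-\int_Ya\wedge\omega_s+n(p),
\end{equation}
where the normalizing function $n$ will be chosen in Section \ref{degree}. Its critical points, called \emph{solutions}, satisfy
\begin{equation}\label{sw}
F=r\omega_s-\tfrac12*q(\Psi),\qquad D_A\Psi=0,
\end{equation}
where $\langle q(\Psi),b\rangle=\langle-i\rho(b)\Psi,\Psi\rangle$ for real one-forms $b$.

The extended Hessian of $r\ell_p$ acts on sections of $(iT^*Y\oplus i\R)\oplus S$ by
\[
L=L(A,\Psi)=\begin{pmatrix}\mathfrak d&V^*\\V&D_A\end{pmatrix},
\]
where $\mathfrak d(b,\phi)=(*db-d\phi,-d^*b)$ and $V(b,\phi)=(\rho(b)+\phi)\Psi$. One has $V^*V=|\Psi|^2$ and $VV^*=|\Psi|^2$, and the first order terms in $D_AV+V\mathfrak d$ cancel. Hence
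\begin{equation}\label{square}
L^2=\nabla^*\nabla+|\Psi|^2+O\bigl(|\mathrm{Rm}|+|F|+|\nabla_A\Psi|\bigr),
\end{equation}
where the error is a bundle endomorphism and $\mathrm{Rm}$ is the Riemann curvature.

A configuration with invertible $L$, for any metric, has an integer \emph{degree}. This is the spectral flow from a fixed reference operator, signed so that the index of $\partial_t+L$ along a path is the initial degree minus the final degree. If $L$ is not invertible, we say that $x$ has degree $k$ whenever $k$ is obtained in this way from arbitrarily small self-adjoint perturbations of $L$. Having degree $k$ is then a closed condition. A gauge transformation in the class $u\in H^1(Y;\Z)$ changes degrees by the even number $\pm\langle u\cup c_1(\fs),[Y]\rangle$, and it preserves $\cL$ when this number is zero.

The equations \eqref{sw} are conformally invariant: if $g$ is replaced by $e^{2\varphi}g$, then $\Psi$ is replaced by $e^{-\varphi}\Psi$. At a solution, $\ker L$ is the sum of the Lie algebra of the stabilizer and the space of linearized solutions modulo gauge. Its dimension is therefore constant under conformal changes, and so the degrees of a solution are unchanged by them. We will do Floer theory in the fixed metric $g$, and make estimates in whichever conformal metric is convenient.

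\subsection{A priori estimates}
In the metric $g_s=|\omega_s|_g\,g$ the form $\omega_s$ has length one. Let $v$ be the unit vector field with $\iota_v\vol=\omega_s$; it spans $\ker\omega_s$. In this metric write $\Psi=\sqrt{2r}\,\psi$. Decompose $\psi=(\alpha,\beta)$ according to the eigenvalues $i,-i$ of $\rho(*\omega_s)$, and put $w=1-|\alpha|^2$. By \cite[Lemma 3.1]{T3}, every solution satisfies
\begin{equation}\label{apriori}
w\geq-\frac Cr,\qquad |\beta|^2\leq\frac Cr\Bigl(|w|+\frac1r\Bigr),\qquad |\nabla^j\alpha|+r^{1/2}|\nabla^j\beta|\leq C_jr^{j/2}.
\end{equation}
These bounds are proved by the maximum principle and local elliptic estimates. They do not involve a primitive of $\omega_s$, and they are uniform in $s$. The Dirac equation bounds $|\nabla_v\alpha|$ by $C(|\nabla\beta|+|\psi|)$, so
\begin{equation}\label{tube}
|dw|\leq Cr^{1/2},\qquad |v(w)|\leq C.
\end{equation}

Define the \emph{energy} to be $\cE(x)=1+r\int_Y|w|\,\vol$. The curvature equation reads $F=rw\,\omega_s+\zeta$ with $|\zeta|\leq Cr|\beta|$. From \eqref{apriori} and the Weitzenb\"ock formula we get
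\begin{equation}\label{integral}
\|\zeta\|_{L^2}^2+\|F\|_{L^1}+\|\nabla_A\psi\|_{L^2}^2\leq C\cE .
\end{equation}

We will also use the metric $\tilde g=rg_s$. In it $\Psi=\sqrt2\,\psi$, the Riemann curvature is $O(1/r)$, and $F$ and $\psi$ have uniformly bounded derivatives of every order.

\begin{lemma}\label{small}
Given $\ep>0$ and $j$, there is $\delta>0$ such that the following holds for large $r$. If $w\leq\delta$ on a unit $\tilde g$-ball, then $|\psi|-1$, $\beta$, $F$ and $\nabla_A\psi$ have $C^j$ norm at most $\ep$, with respect to $\tilde g$, on the concentric ball of radius $1/2$.
\end{lemma}

\begin{proof}
The first three are $C^0$-small by \eqref{sw} and \eqref{apriori}. By interpolation with the bounds on higher derivatives they are small in any given $C^j$ norm. The Weitzenb\"ock formula gives $|\nabla_A\psi|^2\leq C(|d^*d|\psi|^2|+|F|+1/r)$, and we interpolate again.
\end{proof}

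\subsection{The trivial solution}
Fix a small $\delta>0$, and call a solution \emph{trivial} if $w\leq\delta$ everywhere. Then $\alpha$ has no zeros. So trivial solutions occur only in the spin$^c$ structure $\fs^\circ$ for which the $i$-eigenbundle has a unit section $\psi^\circ$.

For this structure there is a unique connection $A^\circ$ with $D_{A^\circ}\psi^\circ=0$ in the metric $g_s$. Indeed, $b\mapsto i\rho(b)\psi^\circ$ identifies real one-forms with the real orthogonal complement of $i\psi^\circ$, while the component of $D_A\psi^\circ$ along $i\psi^\circ$ is a multiple of $d^*q(\psi^\circ)=d^*(*\omega_s)=0$. Let $F^\circ_s$ be the two-form $F$ associated to $A^\circ$.

\begin{lemma}\label{trivial}
If $\delta$ is small and $r$ is large, there is exactly one trivial solution $x^\circ(p)$ up to gauge. Its operator $L$ is invertible, it depends smoothly on $p$, and its energy is bounded.
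\end{lemma}

\begin{proof}
Use H\"older norms for $\tilde g$, and let $y=(A^\circ,\sqrt2\,\psi^\circ)$. This configuration solves \eqref{sw} up to an error $O(1/r)$. By \eqref{square}, $L(y)^2=\nabla^*\nabla+2+O(r^{-1/2})$. The maximum principle and the Schauder estimates therefore bound $L(y)^{-1}\co C^{1,1/2}\to C^{2,1/2}$ independently of $p$. They likewise bound the inverse of the gauge-fixing operator $d^*d+2$.

The inverse function theorem now gives a unique solution in a ball of fixed radius in the Coulomb slice through $y$. It lies within $O(1/r)$ of $y$, so it is trivial, has bounded energy, and has invertible $L$. The same theorem shows that any configuration in a smaller fixed ball about $y$ can be moved into that ball of the slice by a gauge transformation. By Lemma \ref{small}, a trivial solution lies in the smaller ball once $\alpha$ is made a positive multiple of $\psi^\circ$. This proves uniqueness. Smooth dependence follows from the invertibility of $L$.
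\end{proof}

We choose a smooth family of configurations representing $x^\circ(p)$, and normalize degrees in $\fs^\circ$ so that it has degree zero. All trivial solutions then have even degree.

\subsection{Solutions of bounded energy}
For a solution in any spin$^c$ structure put
\[
E(x)=\int_Y\lambda_s\wedge(F-F_s^\circ).
\]
The existence of a closed orbit in the next lemma is due to Taubes \cite[Proposition 2.1]{T3}. We give a proof because we also need the assertions about $E$.

\begin{lemma}\label{orbit}
Let $x_n$ be solutions at $(r_n,s_n)$, where $r_n\to\infty$ and $s_n\to s$, and suppose that $\cE(x_n)$ is bounded. If the $x_n$ are trivial, then $E(x_n)\to0$. If they are nontrivial, then $s\notin\cA$ and $\liminf E(x_n)>0$.
\end{lemma}

\begin{proof}
We may pass to subsequences. By \eqref{integral} we can assume that $r_nw_n\vol$ converges weakly to a finite signed measure $\sigma\geq-C\vol$, and that $\zeta_n$ converges weakly in $L^2$ to some $\zeta$. Since $dF_n=0$,
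\[
\int_Yv(\phi)\,d\sigma+\int_Yd\phi\wedge\zeta=0\qquad\text{for all }\phi\in C^\infty(Y).
\]
In a flow box with coordinates $(t,z)\in\R\times\R^2$, take $\phi=\phi_1(t)\chi_j(z)$. Here the $\chi_j$ are logarithmic cutoffs, converging boundedly to the indicator function of $\{0\}$, with $\|d\chi_j\|_{L^2}\to0$. In the limit we get $\int_{\{z=0\}}\phi_1'\,d\sigma=0$. So the restriction of $\sigma$ to any orbit of $v$ is $\mu\,dt$ for a constant $\mu\geq0$. As $\sigma$ is finite, an orbit with $\mu>0$ is closed.

Suppose that $y_n\to y$ and $w_n(y_n)\geq\delta$. By \eqref{tube}, $w_n\geq\delta/2$ on a tube of length $c$ and radius $cr_n^{-1/2}$ about the orbit of $y_n$. Hence the orbit of $y$ has $\mu\geq c'$, for a fixed $c'>0$. Only finitely many orbits have $\mu\geq c'$. Let $\Gamma$ be the union of the orbits of all such subsequential limits $y$. It is a finite union of closed orbits, empty if the $x_n$ are trivial and nonempty if they are nontrivial.

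On a compact subset of $Y\setminus\Gamma$ we have $w_n<\delta$ for large $n$. There we identify $\fs$ with $\fs^\circ$ by sending $\alpha_n/|\alpha_n|$ to $\psi^\circ$, and write $A_n=A^\circ-ia_n$. Then $|a_n|\leq C(1+|\nabla_{A_n}\psi_n|)$, so $a_n$ is bounded in $L^2$. Also $\psi_n\to\psi^\circ$ in $L^2$. Passing to the limit in $D_{A^\circ}\psi_n=i\rho(a_n)\psi_n$ shows that $a_n\to0$ weakly. Thus $F_n\to F_s^\circ$ as distributions on $Y\setminus\Gamma$. Since $\Gamma$ has volume zero, it follows that
\[
E(x_n)\to\int_\Gamma\lambda_s(v)\,d\sigma .
\]
The lemma follows because $\lambda_s(v)>0$.
\end{proof}

\begin{cor}\label{Epos}
For large $r$, every nontrivial solution satisfies $E\geq c\,\cE$.
\end{cor}

\begin{proof}
Since $\lambda_s(v)>0$ and $rw\geq-C$, the bound \eqref{integral} gives $E\geq c\,\cE-C\cE^{1/2}$. This suffices when $\cE$ exceeds a fixed constant. For the remaining solutions, Lemma \ref{orbit} shows that $E$ is bounded below by a positive constant when $r$ is large.
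\end{proof}

\section{The main degree estimate}\label{degree}

In the contact case, Taubes bounded the left side of \eqref{deg} below by $Cr^{31/16}$ and by $Cr^{2/3}\cE^{4/3}(\log r)^C$ \cite[Propositions 1.9 and 1.10]{T2}. The first bound was improved to $Cr^{3/2}$ in \cite{CS}. Since $\cE\leq Cr$, the following estimate implies bounds of all three types. We prove it by comparing the degree with an Euler number.

\begin{prop}\label{maincalc}
Every solution of degree $k$, reducible or not, satisfies
\begin{equation}\label{deg}
|cs(A)+2\pi^2k|\leq Cr^{1/2}\cE .
\end{equation}
\end{prop}

\begin{proof}
Work in the metric $\tilde g$ and put $N=r^{1/2}\cE$. Take $\delta$ small, let $Z=\{w\geq\delta\}$, and let $Z'$ be the closed $2$-neighborhood of $Z$. Each point of $Z$ is the center of a ball of fixed radius on which $w\geq\delta/2$. Since $\int|w|\,\vol_{\tilde g}\leq N$, we get $\vol(Z')\leq CN$.

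\emph{Step 1: there is a unit spinor $\hat\psi$, with uniformly bounded derivatives, that equals $\psi/|\psi|$ outside $Z'$.} We use the coloring device of \cite{Do}. Cover $Z$ by unit balls whose centers form a $1$-separated subset of $Z$. Divide these into a bounded number of families, in each of which the doubled balls are disjoint. Put $\psi_0=\psi$ and $\ep_0=1/2$.

Suppose that $|\psi_{j-1}|\geq\ep_{j-1}$ outside $Z$ and on the balls of the first $j-1$ families. For a ball $B$ of the $j$th family, trivialize $S$ over $2B$ by radial parallel transport. Then $\psi_{j-1}(B)$ is a Lipschitz image of a three-ball in $\R^4$, so its $\ep_j$-neighborhood has volume at most $C\ep_j$. If $\ep_j=c\,\ep_{j-1}^4$ with $c$ small, this neighborhood misses some vector of length less than $\ep_{j-1}/2$. Subtract that vector from $\psi_{j-1}$, using a cutoff function supported in $2B$ and equal to one on $B$. Doing so for every $B$ in the family produces $\psi_j$. After the last family we normalize to obtain $\hat\psi$.

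\emph{Step 2: replacing $\Psi$ by a large multiple of $\hat\psi$ changes the degree by $O(N)$.} By \eqref{square} there is a uniform $K\geq2$ such that $L(A,K'\hat\psi)$ is invertible for all $K'\geq K$. Let $\hat k$ be the corresponding degree. For $0\leq t\leq1$ put
\[
\Psi_t=(1-t)\Psi+tK\hat\psi,\qquad L_t=L(A,\Psi_t).
\]
Outside $Z'$, Lemma \ref{small} gives $|\Psi_t|\geq1$, $|F|\leq\ep$ and $|\nabla_A\Psi_t|\leq10\ep|\Psi_t|$, where $\ep$ is as small as we like if $\delta$ was chosen small. So \eqref{square} implies
\[
\|L_t\xi\|_{L^2}^2\geq\tfrac12\|\xi\|_{L^2}^2-C\int_{Z'}|\xi|^2 .
\]
Let $\xi_1,\dots,\xi_m$ be orthonormal eigenvectors of $L_t$ with eigenvalues in $[-\frac12,\frac12]$. Then $\int_{Z'}|\xi_i|^2\geq c$ for each $i$. Local elliptic estimates give $\|\xi\|_{C^0}\leq C\|\xi\|_{L^2}$ on the span of the $\xi_i$, whence $\sum_i|\xi_i|^2\leq C$ pointwise. Integrating over $Z'$ gives $m\leq CN$.

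The operator norm of $\partial_tL_t$ is uniformly bounded. So $[0,1]$ splits into a bounded number of intervals on each of which eigenvalues move by less than $1/2$. Each interval contributes $O(N)$ to the spectral flow, and $\dim\ker L_0=O(N)$. Hence $|k-\hat k|\leq CN$.

\emph{Step 3: $\hat k$ is given by an Euler number.} Fix a unit spinor $\psi_*$, which exists because $S$ has real rank four. For large $K'$ the configuration $(A_0,K'\psi_*)$ has a degree $k_*$ that is independent of $r$ and $s$. Let $e$ be the Euler number of $S$ over $[0,1]\times Y$ relative to the boundary sections $\psi_*$ and $\hat\psi$. Then
\[
k_*-\hat k=e .
\]
This follows by excision, as in \cite[Section 3]{KM97}. The left side is the index of the linearized Seiberg--Witten operator on $\R\times Y$ at an interpolating configuration, whose spinor we take to be a large multiple of a section with transverse zeros. By the four-dimensional version of \eqref{square}, the operator is coercive away from those zeros. The index is therefore a sum of local contributions, each depending only on the sign of the zero. The contributions equal the signs, because on a closed four-manifold the index is the Euler number of $S^+$.

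\emph{Step 4: computation of $e$.} For a path of connections from $A_0$ to $A$, the second Chern form of $S$ on $[0,1]\times Y$ is $F\wedge F/4\pi^2$. Its integral is $cs(A)/2\pi^2$. By Chern's transgression formula, $e-cs(A)/2\pi^2$ is the difference of two boundary integrals. The one belonging to $(A_0,\psi_*)$ is bounded. The other is at most
\[
C\int_Y\Bigl(|\nabla_A\hat\psi|^3+(|F|+|\mathrm{Rm}|)\,|\nabla_A\hat\psi|\Bigr)\vol ,
\]
an expression that is unchanged by constant rescaling of the metric. The region $Z'$ contributes $O(N)$ by Step 1. Outside $Z'$ we compute in $g_s$, where $|\nabla_A\hat\psi|\leq C|\nabla_A\psi|\leq Cr^{1/2}$. By \eqref{integral} the contribution is at most
\[
Cr^{1/2}\int_Y\bigl(|\nabla_A\psi|^2+|F|+1\bigr)\vol\leq CN.
\]
Steps 2--4 together give \eqref{deg}.
\end{proof}

We now choose the function $n$ in \eqref{action}. First take it to depend only on $s$, with $n'(s)=\int_Y\lambda_s\wedge(F_s^\circ-F_0)$. Differentiating with $x$ held fixed, and using $\partial_s\omega_s=d\lambda_s$, we find at any solution
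\begin{equation}\label{partials}
\partial_s\ell_p(x)=-E(x),\qquad \partial_r\ell_p(x)=-r^{-2}cs(A).
\end{equation}
If $\fs\neq\fs^\circ$ we keep this choice. If $\fs=\fs^\circ$ we subtract the action of $x^\circ(p)$, so that from now on $\ell_p(x^\circ(p))=0$. By \eqref{partials}, Lemmas \ref{trivial} and \ref{orbit}, and Proposition \ref{maincalc}, the subtracted function has $s$-derivative $o(1)$ and $r$-derivative $O(r^{-3/2})$. Corollary \ref{Epos} and Proposition \ref{maincalc} now give the inequalities announced in the introduction.

\begin{cor}\label{slopes}
Fix $\fs$ and a finite set of degrees. For large $r$, every nontrivial solution $x$ having one of these degrees satisfies
\[
\partial_s\ell_p(x)\leq-c\,\cE(x),\qquad|\partial_r\ell_p(x)|\leq Cr^{-3/2}\cE(x).
\]
At trivial solutions of degree zero both derivatives vanish.\qed
\end{cor}

\section{Transporting Floer cycles}\label{floer}

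Fix $\fs$ and a finite interval $J$ of degrees. Statements about complexes, chain maps and homotopies refer to degrees in $J$, which we take large enough to contain those of interest and their neighbors. Let $P=[r_0,R]\times I$ with $r_0$ large. In this section constants may depend on $P$ and $J$.

\subsection{The complexes}
We consider two cases.

In the \emph{nonexact case} $\kappa\neq0$. Then $r\kappa\neq\pi c_1(\fs)$ for large $r$, so there are no reducible solutions.

In the \emph{exact case} $\kappa=0$, and we assume that $c_1(\fs)$ is torsion and that the helicity
\[
\mathrm{Hel}(s)=\int_Y\theta_s\wedge\omega_s,\qquad d\theta_s=\omega_s,
\]
does not vanish on $I$. A reducible solution has $cs=\frac12r^2\mathrm{Hel}(s)$. By Proposition \ref{maincalc} its degrees are $-r^2\mathrm{Hel}(s)/4\pi^2+O(r^{3/2})$. In the complexes of \cite{KM}, each reducible critical point contributes a tower of generators that begins within a bounded distance of its degree. The tower extends upward for $\check{HM}$ and downward for $\widehat{HM}$. We use $\widehat{HM}$ if $\mathrm{Hel}>0$ and $\check{HM}$ if $\mathrm{Hel}<0$. For large $r_0$ and small perturbations, all generators with degree in $J$ are then irreducible. The matrix entries of differentials, continuation maps and homotopies between such generators count ordinary trajectories.

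Let $\cP$ be a large Banach space of tame perturbations \cite[Section 11.6]{KM}. We regard its elements as gauge-invariant functions $f$. Cylinder functions are bounded, so we can arrange that $\sup|f|\leq\|f\|$. A \emph{datum} is a pair $\bp=(p,f)$ with $p\in P$ and $f$ small, and its action is $\ell_\bp=\ell_p+f/r$. It is \emph{regular} if its critical points and trajectory spaces are transversely cut out. For each $p$ this holds for a dense set of $f$ \cite[Sections 15 and 29]{KM}.

Let $\cB$ be the space of configurations modulo gauge. Let $\tilde\cB$ be the quotient by only those gauge transformations whose class pairs trivially with both $c_1(\fs)$ and $\kappa$. The action and the degree are defined on $\tilde\cB$. For regular $\bp$, let $\bC_k(\bp)$ consist of the formal $\Z/2$-sums of critical points of degree $k$ in $\tilde\cB$ that have finitely many terms above any action level. Write $\ell(z)$ for the largest action of a term of $z$. The Floer differential $\partial$ \cite[Sections 22, 29 and 30]{KM} lowers $\ell$. Denote the homology by $\bH_k(\bp)$.

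The degree-preserving deck transformations of $\tilde\cB$ shift the action by constants independent of $\bp$, and this embeds them as a subgroup of $\R$. Let $\Lambda$ be the Novikov field of this subgroup over $\Z/2$. Then $\bC_k(\bp)$ is a finite-dimensional vector space over the complete field $\Lambda$, with norm $e^{\ell}$. In particular its linear subspaces are closed, and linear maps on it are bounded.

We will repeatedly use compactness \cite[Sections 10.7 and 11.6]{KM}. The solutions of degree $k$ over $P$ form a compact set modulo degree-preserving gauge transformations. Critical points of degree $k$ for a convergent sequence of data subconverge, modulo the same group, to critical points of degree $k$.

\subsection{Continuation maps}
When $c_1(\fs)$ is not torsion, the periods of $\ell_p$ vary with $r$, and energy bounds for continuation maps are not automatic. We obtain them by adapting an idea of L\^e and Ono \cite{LO}. Call $f$ \emph{good} if, for every $p\in P$, the irreducible critical points of $(p,f)$ form a totally disconnected subset of $\cB$.

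\begin{lemma}\label{good}
Good perturbations are dense.
\end{lemma}

\begin{proof}
Consider tuples $(p,f,x_1,\dots,x_4)$ in which the $x_i\in\tilde\cB$ are irreducible critical points of $(p,f)$, with distinct images in $\cB$ and with equal action. By \cite[Proposition 11.2.1]{KM}, elements of $\cP$ realize arbitrary values at the $x_i$, together with arbitrary differentials on the kernels of the Hessians. So these tuples form a Banach manifold. Its projection to $\cP$ is Fredholm of index $\dim P-3=-1$, and by the Sard--Smale theorem a generic $f$ is not in the image.

For such an $f$ and any $p$, the action is locally finite-to-one on the irreducible critical set. Its critical values have measure zero, by Sard's theorem applied to local finite-dimensional reductions. Hence every small connected subset of the irreducible critical set is a point. Since that set is locally compact, it is totally disconnected.
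\end{proof}

Let $\bp(t)$, $t\in\R$, be a path of data from $\bp_-$ to $\bp_+$ that is locally constant outside at most two unit intervals. Let $\nu$ be the size of $\dot\bp$ in a fixed high $C^j$ norm. A \emph{trajectory} is a solution of $\dot x=-\operatorname{grad}(r\ell_{\bp(t)})$ with critical limits $x_\pm$. Put $W=\int_\R\|\dot x\|_{L^2}^2\,dt$.

The compactness theorem on finite cylinders \cite[Section 10.7]{KM} has the following standard consequence.
\begin{itemize}
\item[($*$)] Let $U\subset\cB$ be a neighborhood of the critical set of a datum $\bp_0$. There is $\ep>0$ such that, if $\bp(t)$ stays close to $\bp_0$ and $\nu$ is small, then any trajectory with $\int_{j-1}^{j+2}\|\dot x\|^2<\ep$ lies in $U$ for $t\in[j,j+1]$.
\end{itemize}

\begin{lemma}\label{cont}
Let $\bp_0=(p_0,f)$. Assume either that $f$ is good or that $r$ is constant along $\bp(t)$. If $\bp(t)$ stays sufficiently close to $\bp_0$ and $\nu$ is sufficiently small, then every trajectory starting in a degree in $J$ satisfies
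\begin{equation}\label{drop}
\ell_{\bp_+}(x_+)-\ell_{\bp_-}(x_-)\leq-\frac W{2R}+C\nu .
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{chain}
\frac d{dt}\ell_{\bp(t)}(x(t))=-\frac1r\|\dot x\|^2+(\partial_t\ell_{\bp(t)})(x(t)).
\end{equation}
Put $h(x)=\int_Ya\wedge F_0$, so that $\cL-h=\frac12\int a\wedge da+\frac12\int\langle D_A\Psi,\Psi\rangle$. The Weitzenb\"ock formula gives
\[
\|F\|_{L^2}^2+\|\nabla_A\Psi\|_{L^2}^2+\|\Psi\|_{L^4}^4\leq C(1+\|\dot x\|^2).
\]
So the last term in \eqref{chain} is bounded by $C\nu(1+\|\dot x\|^2+|h(x)|)$, and $h$ can be omitted if $r$ is constant. That term is supported in two unit intervals. It therefore suffices to prove
\begin{equation}\label{hbound}
|h(x(t))|\leq C(1+W)
\end{equation}
when $f$ is good. We may assume that $c_1(\fs)$ is not torsion, as otherwise $h=0$.

The critical set of $\bp_0$ is then compact, irreducible and totally disconnected. So it has a neighborhood $U$ such that $h$ oscillates by at most one on each component of the preimage of $U$ in $\tilde\cB$. Apply ($*$). Its hypothesis fails for at most $3W/\ep$ integers $j$. Since $|\dot h|\leq C\|\dot x\|$, the total variation of $h$ on the corresponding intervals $[j,j+1]$ is at most $CW$. The other intervals form at most $1+3W/\ep$ blocks, on each of which $x$ stays in $U$ and $h$ changes by at most one. Finally, $h(x_-)$ is bounded by compactness, because the degree of $x_-$ lies in $J$. This proves \eqref{hbound}.
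\end{proof}

The inequality \eqref{drop} bounds $W$ in terms of the actions at the ends. This is the bound required for compactness and for convergence of the Novikov sums. The usual construction \cite[Sections 24--26]{KM} therefore gives continuation maps between regular data near $\bp_0$, and chain homotopies expressing the composition law. All of them raise action by at most $C\nu$. We define the maps using straight segments, with an arbitrarily small deformation in $\cP$ to achieve transversality.

For fixed good $f$, the groups $\bH_k$ thus form a local system over $P$. It is trivial because $P$ is a rectangle. Lemma \ref{cont} with constant $r$ also compares different small perturbations at the same $p$. So the isomorphism type of $\bH_k(\bp)$ does not depend on $\bp$, and we denote it by $\bH_k(\fs)$.

\subsection{The change of action along a path}
When $\fs=\fs^\circ$, the nondegenerate solution $x^\circ$ persists under small perturbations, with action close to zero. We keep the same name for it.

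\begin{prop}\label{transport}
Let $\gamma\co[0,1]\to P$ be a polygonal path. For some degrees $k\in J$, let $m_k$ be a function, continuous on each closed edge, such that
\begin{equation}\label{mk}
\frac{\partial}{\partial\tau}\ell_{\gamma(\tau)}(x)<m_k(\tau)\quad\text{for every solution $x$ of degree $k$ at $\gamma(\tau)$.}
\end{equation}
Let $f$ be good and sufficiently small. Let $\bp_-,\bp_+$ be regular data over $\gamma(0),\gamma(1)$ whose perturbations are sufficiently close to $f$. Then there is a chain map $\Phi\co\bC_*(\bp_-)\to\bC_*(\bp_+)$ with the following properties.
\begin{itemize}
\item[(i)] $\ell(\Phi z)\leq\ell(z)+\int_0^1m_k$ for $z\in\bC_k(\bp_-)$.
\item[(ii)] If $\bp_-=\bp_+$, then $\Phi$ induces the identity on homology.
\item[(iii)] Suppose that $\fs=\fs^\circ$ and $m_0\geq0$. There is $\hbar>0$, depending only on $P$, such that $x^\circ$ has the same coefficient in $z$ and in $\Phi z$ whenever $z\in\bC_0(\bp_-)$ and $\ell(z)+\int_0^1m_0<\hbar$.
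\end{itemize}
\end{prop}

\begin{proof}
By compactness, \eqref{mk} remains true for the critical points of $(\gamma(\tau),f)$ when $f$ is small. Subdivide $\gamma$ finely. Then choose regular data very close to $f$ over the subdivision points, and let $\Phi$ be the composition of the continuation maps. Property (ii) is the triviality of the local system.

For (i), fix $\tau_0$ on a closed edge and put $\bp_0=(\gamma(\tau_0),f)$. The critical points of $\bp_0$ of degree $k$ are irreducible. Since $f$ is good, each has arbitrarily small neighborhoods in the critical set that are both open and closed. We can therefore choose a neighborhood $U$ of the critical set with the following property: on each component of its preimage in $\tilde\cB$ that contains a critical point of degree $k$, the inequality in \eqref{mk} holds, with a uniform margin, for all $\tau$ near $\tau_0$. Let $\ep$ be given by ($*$).

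Consider a short step $[\tau',\tau'']$ near $\tau_0$, and a trajectory for this step that starts in degree $k$. If $W<\ep$, the trajectory stays in one of the components just described. Then \eqref{chain} shows that its action increases by at most $\int_{\tau'}^{\tau''}m_k$, the margin absorbing the small change of perturbation. If $W\geq\ep$, then by \eqref{drop} the increase is at most $-\ep/2R+C\nu$, which is again less than $\int_{\tau'}^{\tau''}m_k$ for a short step. Finitely many such neighborhoods of points $\tau_0$ cover $[0,1]$. Summing over a sufficiently fine subdivision proves (i), as well as the corresponding bound at each intermediate stage.

For (iii), recall that $x^\circ(p)$ is nondegenerate for all $p\in P$. By ($*$) and the compactness of $P$, there is $\ep_1>0$ with the following property, for small $f$ and short steps: a trajectory that ends at $x^\circ$ and has $W<\ep_1$ stays in a small neighborhood of $x^\circ$. By the implicit function theorem that neighborhood contains exactly one trajectory, and it starts at $x^\circ$. By \eqref{drop}, every other trajectory of the step that runs from degree zero to $x^\circ$ starts at action at least $\hbar=\ep_1/4R$. The images of $z$ have action less than $\hbar$ at every stage, so the coefficient of $x^\circ$ never changes.
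\end{proof}

\section{Floer homology in the absence of closed characteristics}\label{vanish}

\begin{prop}\label{key}
Suppose that $\cA$ has positive measure.
\begin{itemize}
\item[(i)] In both the exact and the nonexact case, $\bH_k(\fs)=0$ unless $\fs=\fs^\circ$ and $k$ is the degree of a trivial solution.
\item[(ii)] In the nonexact case, $\bH_0(\fs^\circ)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
Write $I=[s_0,s_2]$. Choose $s_1$ and $\ep>0$ so that $\cA$ meets both
\[
I_-=[s_0+\ep,s_1-\ep]\quad\text{and}\quad I_+=[s_1+\ep,s_2]
\]
in sets of positive measure. Fix $\fs$ and $J$, and let $c,C$ be as in Corollary \ref{slopes}. We first describe two kinds of paths, with functions $m$ that satisfy \eqref{mk} for all nontrivial solutions with degree in $J$.

Fix $r_0$ so large that $(C/c)\int_{r_0}^\infty r^{-3/2}dr<\ep/2$. For \emph{every} $R>r_0$ there are then polygonal paths from $(r_0,s)$ to $(R,s+\ep)$, and from $(R,s-\ep)$ to $(r_0,s)$, along which
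\[
c\,\dot s>Cr^{-3/2}|\dot r| .
\]
By Corollary \ref{slopes} we may take $m=0$ on these paths. All changes of $r$ below are made along them.

Next consider the segments $\{R\}\times I_\pm$, parametrized by $s$. Let $e_R(s)$ be the minimum of $R$ and the energies of the nontrivial solutions at $(R,s)$. This function is lower semicontinuous, by compactness and Lemma \ref{trivial}. By Lemma \ref{orbit}, $e_R(s)\to\infty$ as $R\to\infty$ for each $s\in\cA$. Fatou's lemma gives $\int_{I_\pm}e_R\to\infty$. A bounded lower semicontinuous function is an increasing limit of continuous ones. So for any $M$, and all large $R$, there is a continuous $m>-c\,e_R$ with
\begin{equation}\label{bigdrop}
\int_{I_\pm}m\,ds<-M .
\end{equation}
By Corollary \ref{slopes} this $m$ satisfies \eqref{mk} for nontrivial solutions.

(i) Suppose that all solutions of degree $k$ are nontrivial. Consider the loop
\[
(r_0,s_0)\to(R,s_0+\ep)\to(R,s_1-\ep)\to(r_0,s_1)\to(r_0,s_0).
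\]
On the last edge we can take $m_k$ to be a constant independent of $R$. By \eqref{bigdrop} we can then choose $R$ so that $\int m_k<-1$ around the loop. Proposition \ref{transport} gives a chain map $\Phi$ that induces the identity on homology and lowers the action on $\bC_k$ by at least one. If $z\in\bC_k$ is a cycle, the boundaries $z-\Phi^jz$ converge to $z$. The space of boundaries is closed, so $z$ is a boundary.

(ii) Let $\fs=\fs^\circ$. By (i), $\bH_{-1}(\fs)=0$. Suppose that also $\bH_0(\fs)=0$, and put $p_*=(r_0,s_1)$. We claim that there is $b$ with the following property, for all regular data $(p_*,f)$ with $f$ small:
\begin{equation}\label{depth}
\text{each cycle $z$ of degree $-1$ or $0$ equals $\partial y$ for some $y$ with $\ell(y)\leq\ell(z)+b$.}
\end{equation}
For one regular datum this holds because a linear right inverse of $\partial$ is bounded. It passes to the others, after increasing $b$, by the homotopy equivalences provided by Lemma \ref{cont} with constant $r$. Note that $b$ does not depend on $R$.

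Consider the paths
\begin{align*}
\gamma_-&\co(R,s_0+\ep)\to(R,s_1-\ep)\to p_*,\\
\gamma_+&\co p_*\to(R,s_1+\ep)\to(R,s_2).
\end{align*}
Solutions of odd degree are nontrivial. So for large $R$ we can arrange that $\int m_{\pm1}<-b-2$ on each path. Having fixed $R$, choose $\eta>0$ with $3\eta<\min(\hbar,1)$. By Corollary \ref{slopes} we may take $m_0=\eta$ on both paths. Apply Proposition \ref{transport}, using the same datum over $p_*$ for both paths, and with $f$ so small that $|\ell(x^\circ)|<\eta$ throughout. Call the resulting maps $\Phi_\pm$.

The chain $\Phi_-x^\circ$ contains $x^\circ$ and has action less than $2\eta$. Its boundary $\Phi_-\partial x^\circ$ has action less than $-b-1$. By \eqref{depth} this boundary is $\partial y$ for some $y$ with $\ell(y)<-1$, and such a $y$ does not contain $x^\circ$. Thus $z=\Phi_-x^\circ-y$ is a cycle that contains $x^\circ$ and has $\ell(z)<2\eta$.

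By \eqref{depth} again, $z=\partial y'$ with $\ell(y')<b+2\eta$. Hence $\Phi_+z=\partial\Phi_+y'$ has action less than $-1$. But $\Phi_+z$ contains $x^\circ$ by Proposition \ref{transport}(iii), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (i)$\Rightarrow$(iii)]
After shrinking $I$ we may assume that it is compact and that $\cA$ still has positive measure. We use the three parts of Theorem A in the Appendix.

Suppose that $\kappa=0$. Since $\mathrm{Hel}'(s)=2\int_Y\lambda_s\wedge\omega_s>0$, the helicity has at most one zero, and we may shrink $I$ to avoid it. Take $\fs$ to come from a spin structure. We are then in the exact case. By Theorem A(i), $\bH_k(\fs)\neq0$ for infinitely many $k$. But any trivial solution in $\fs$ has degree zero, since $c_1(\fs)$ is torsion. This contradicts Proposition \ref{key}(i).

Suppose that $\kappa$ is rational and nonzero. For infinitely many $\fs$, the real class $c_1(\fs)$ is a positive multiple of $\kappa$. For any such $\fs$ and large $r$, the periods of $r\ell_p$ are a negative multiple of those of $\cL$. In the language of \cite[Section 29]{KM}, the perturbation is negatively monotone. Here $\Lambda=\Z/2$, and the groups $\bH_k(\fs)$ are the graded pieces of $HM_*(Y,\fs,c_-)$, repeated periodically. By Theorem A(ii) one of them is nonzero for some $\fs\neq\fs^\circ$. This again contradicts Proposition \ref{key}(i).

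So $\kappa$ is irrational, and in particular $b_1(Y)\geq2$. The Seiberg--Witten invariant $SW_Y(\fs)$ is then the signed count of gauge classes of critical points of any regular datum. Up to sign, it is the Euler characteristic over $\Lambda$ of $\bH_*(\fs)$, with degrees taken modulo the shifts caused by gauge transformations. Proposition \ref{key} gives
\[
\sum_\fs SW_Y(\fs)=\pm\dim_\Lambda\bH_0(\fs^\circ)\neq0 .
\]
Pulling $\omega$ back to a connected finite cover of $Y$ does not change $\cA$. So the same sum is nonzero for every such cover. By Theorem A(iii), $Y$ is a principal circle bundle over $T^2$.
\end{proof}

\section{Examples}\label{ex}

\subsection{Circle bundles over the torus}
The following two examples prove (iii)$\Rightarrow$(ii) in Theorem \ref{main}. They are taken from \cite{Ze} and from the proof of \cite[Lemma 2.2]{U}.

\begin{ex}[The three-torus]
Represent an irrational class on $T^3$ by a constant two-form $\omega_0$. Its kernel is spanned by the Poincar\'e dual vector, which is not proportional to an integer vector. If $\lambda$ is a constant one-form with $\lambda\wedge\omega_0\neq0$, then $\omega_0+ds\wedge\lambda$ is symplectic and no level has a closed characteristic.
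\end{ex}

\begin{ex}[Nontrivial bundles]
Let $Y\to T^2$ be a principal circle bundle with a connection form $\vartheta$ such that $d\vartheta=e\,dx\wedge dy$, where $e\neq0$. By the Gysin sequence, each class in $H^2(Y;\R)$ is $[\vartheta\wedge\phi]$ for a unique constant one-form $\phi$ on $T^2$. The class is irrational exactly when the coefficients of $\phi$ are rationally independent. The form
\[
\omega=dx\wedge dy+\vartheta\wedge\phi+d(s\vartheta)
\]
represents this class and is symplectic for small $|s|$. On each level, the characteristic line field projects isomorphically onto $\ker\phi$. So it has no closed leaves.
\end{ex}

\subsection{Aspherical four-manifolds}
\begin{proof}[Proof of Corollary \ref{conjfalse}]
Let $\omega$ be an aperiodic form on a closed aspherical $X$. By Theorem \ref{main}, $X$ contains a principal circle bundle $Y$ over $T^2$ with $[\omega|_Y]$ irrational. The group $\pi_1(Y)$ is torsion-free and nilpotent, of Hirsch length three.

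Suppose that $\pi_1(Y)\to\pi_1(X)$ is not injective. Its image is then nilpotent of Hirsch length at most two, and is torsion-free because $\pi_1(X)$ is. So the image is $\Z^j$ with $j\leq2$, and the inclusion of $Y$ factors up to homotopy through $T^j$. Every class in $H^2(T^j;\R)$ is rational, which contradicts the irrationality of $[\omega|_Y]$.

Nilpotent subgroups of the fundamental group of a closed negatively curved manifold are cyclic. Hence, for each manifold listed in (i)--(iii), nilpotent subgroups of the fundamental group have Hirsch length at most two.
\end{proof}

\begin{ex}[Products of surfaces]
The manifold $\Sigma_g\times\Sigma_h$ admits an aperiodic symplectic form if and only if $\min(g,h)=1$. Corollary \ref{conjfalse} excludes $\min(g,h)\geq2$, and \cite[Theorem 1.2]{U} excludes $\min(g,h)=0$.

On $T^2\times\Sigma_h$ with $h\geq1$, Usher's perturbation applies. Take an area form $\omega_\Sigma$, and a closed one-form $\theta$ on $\Sigma_h$ with period one on a simple closed curve. For irrational $u$, the symplectic form $dx\wedge(dy+u\theta)+\omega_\Sigma$ has no closed characteristics on the product of $T^2$ with any parallel copy of that curve.
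\end{ex}

\subsection{Rational forms}
\begin{proof}[Proof of Corollary \ref{rational}]
The critical values of $H$ form a closed set of measure zero. The remaining values in $H(X)$ are covered by countably many intervals $I$ over which $H$ is a trivial fibration with nonempty compact fiber. Apply Theorem \ref{main} to a component $I\times Y$ of $H^{-1}(I)$, on which the class of $\omega$ is rational.

On a closed manifold, any symplectic form can be made rational by adding a small closed two-form. Applied to Zehnder's form on $T^4$, or to any of the four-dimensional examples of \cite{U}, this deforms an aperiodic form into one that is not aperiodic.
\end{proof}

Besides the standard $T^4$, the corollary covers all projective surfaces with Hodge forms, all exact symplectic four-manifolds, and all twisted cotangent bundles of closed connected surfaces.

\section*{Appendix: The topological input}

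The following theorem is a combination of known results. Floer homology has coefficients in $\Z/2$ and is taken without completion. We write $c_b$ for a balanced perturbation and $c_-$ for a negatively monotone one \cite[Definition 29.1.1]{KM}.

\begin{appthm}
Let $Y$ be a closed connected oriented three-manifold.
\begin{itemize}
\item[(i)] If $c_1(\fs)$ is torsion, then $\check{HM}_*(Y,\fs)$ and $\widehat{HM}_*(Y,\fs)$ are each nonzero in infinitely many degrees.
\item[(ii)] For all but finitely many $\fs$ with $c_1(\fs)$ not torsion, $HM_*(Y,\fs,c_-)\neq0$.
\item[(iii)] Suppose that $b_1(Y)\geq2$ and that $\sum_\fs SW_{Y'}(\fs)\neq0$ for every connected finite cover $Y'$ of $Y$. Then $Y$ is a principal circle bundle over $T^2$.
\end{itemize}
\end{appthm}

\begin{proof}
(i) The integral groups have positive rank in infinitely many degrees \cite[Section 35.1]{KM}. Apply the universal coefficient theorem.

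(ii) By \cite[Sections 31.1 and 31.5]{KM},
\[
\check{HM}_*(Y,\fs,c_b)\cong HM_*(Y,\fs),\qquad\widehat{HM}_*(Y,\fs,c_b)\cong HM_*(Y,\fs,c_-).
\]
The group $HM_*(Y,\fs)$ vanishes for all but finitely many $\fs$ \cite[Proposition 3.1.1]{KM}. When it vanishes, the long exact sequence identifies $HM_*(Y,\fs,c_-)$ with $\overline{HM}_*(Y,\fs,c_b)$; compare \cite[Corollary 1.5]{LT}. The latter group is nonzero over every coefficient ring, by a theorem of Cristofaro-Gardiner, Prasad and Zhang \cite{CPZ}. See \cite[Section 2.1]{CPPZ} for the statement for general $Y$.

(iii) We follow \cite{FV}. By Meng and Taubes \cite{MT}, the sum of the Seiberg--Witten invariants is, up to sign, the sum of the coefficients of the Alexander polynomial. That sum vanishes when $b_1>3$ \cite[Section II.5.2 and Theorem IX.2.2]{Tu}. So every connected finite cover of $Y$ has $b_1\leq3$.

Now use geometrization. If $Y$ were not prime, then by residual finiteness $\pi_1(Y)$ would surject onto a free product of two nontrivial finite groups, one of order at least three. Such a product is virtually a nonabelian free group, so $b_1$ would be unbounded on finite covers. It is also unbounded if $Y$ is hyperbolic \cite{Ag}. Since $b_1(Y)\geq2$, it follows that $Y$ is irreducible and contains an incompressible torus. As shown in \cite[Section 2]{FV}, using theorems of Kojima and Luecke, the bound on $b_1$ then forces $Y$ to be a torus bundle over the circle. Its monodromy is unipotent because $b_1(Y)\geq2$. Hence $Y$ is a principal circle bundle over $T^2$.
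\end{proof}

\end{document}
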